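\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{Borel circle squaring with few independent translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a ball and a cube of the same volume in $\R^k$ are equidecomposable with Borel pieces using translations from a group of rank $k+2$. For $k\geq 2$ no group of smaller rank suffices, even with arbitrary pieces. The upper bound holds for any two bounded Borel sets of the same positive measure whose boundaries have upper Minkowski dimension less than $k-k/(k+3)$, and for almost every choice of $k+2$ generators. If the boundaries have dimension at most $k-\alpha$ with $0<\alpha\leq 1$, then rank at most $k+3+\log_2(k/\alpha)$ suffices. This strengthens the equidecomposition theorem of Marks and Unger, for which the earlier bound on the rank exceeds $k+k/\alpha$. The main tool is a discrepancy estimate for random lattices, which we derive from the Kakeya maximal inequality over finite fields.
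\end{abstract}

\maketitle

\section{Introduction}

Tarski's circle squaring problem \cite{T} asks for a partition of a disk into finitely many sets which can be moved so as to partition a square. Laczkovich \cite{L90} found one in which all the motions are translations, and in \cite{L92} he extended this to all sets with small boundary in any dimension. Grabowski, M\'ath\'e, and Pikhurko \cite{GMP} made the pieces Lebesgue and Baire measurable, and Marks and Unger made them Borel. We write $\lambda$ for Lebesgue measure and $\Delta$ for upper Minkowski dimension.

\begin{thm}[{\cite[Theorem 1.2]{MU}}]\label{MU_thm}
Let $A,B\subset\R^k$ be bounded Borel sets with $\lambda(A)=\lambda(B)>0$ and $\Delta(\partial A),\Delta(\partial B)<k$. Then there is an equidecomposition of $A$ and $B$ by translations whose pieces are Borel.
\end{thm}

The pieces have since been improved further. M\'ath\'e, Noel, and Pikhurko \cite{MNP} obtained pieces which themselves have small boundary. Unger, Varadarajan, and Weilacher \cite{UVW} squared the circle with pieces that are both $F_\sigma$ and $G_\delta$. Marks and Unger \cite{MU2} showed that the translation vectors can have algebraic coordinates.

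This paper is about the number of independent translations that are needed. Given a subgroup $\Gamma\leq\R^k$, we call $A$ and $B$ \emph{$\Gamma$-equidecomposable} if they are equidecomposable using translations by elements of $\Gamma$. The \emph{rank} of $\Gamma$ is the dimension of its span over $\mathbb{Q}$. Gardner \cite{G} proved that the circle cannot be squared using a locally discrete group. The proofs cited above pass to a $k$-dimensional torus and use $d$ translations of this torus, so they produce a group of rank $k+d$. If the boundaries have dimension at most $k-\alpha$, then the proof in \cite{MU} takes $d>2k/\alpha$. The best general bound we know of is $d>k/\alpha$, which is the form of Laczkovich's estimate used in \cite[Section 2.1]{MNP}. Thus even for boundaries of dimension $k-1$ it gives rank $2k+1$. For the disk and the square, and for some other plane domains, Laczkovich's first proof \cite{L90} already works with $d=2$.

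We show that $d=2$ works for boundaries of dimension $k-1$ in every $\R^k$, and that in general the bound on $d$ can be lowered exponentially.

\begin{thm}\label{main_thm}
Let $k\geq1$ and $0<\alpha\leq1$. Let $A,B\subset\R^k$ be bounded Borel sets with $\lambda(A)=\lambda(B)>0$ and $\Delta(\partial A),\Delta(\partial B)\leq k-\alpha$. Let $d\geq2$ be an integer such that
\begin{equation}\label{range}
\frac{k}{\alpha}<\max\left\{(d-1)(k+d)+1,\ 2^{d-2}\right\}.
\end{equation}
Then for almost every $(v_1,\ldots,v_{k+d})\in(\R^k)^{k+d}$, the sets $A$ and $B$ are equidecomposable using Borel pieces and translations from $\Z v_1+\cdots+\Z v_{k+d}$. In particular, one may take
\begin{enumerate}
\item $d=2$, provided that $\alpha>k/(k+3)$;
\item $d=\lceil 1/\alpha\rceil+1$, whatever the value of $k$;
\item $d=\lfloor\log_2(k/\alpha)\rfloor+3$.
\end{enumerate}
\end{thm}

Part (3) applies to every pair of sets in Theorem~\ref{MU_thm}. Part (1) applies to all convex bodies and all bounded Lipschitz domains, and in the plane it allows any boundary of dimension less than $8/5$. The rank $k+2$ in part (1) cannot be lowered.

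\begin{thm}\label{lower_thm}
Let $k\geq2$. If a ball and a cube in $\R^k$ are $\Gamma$-equidecomposable, with arbitrary pieces, then $\Gamma$ has rank at least $k+2$.
\end{thm}

So the least rank of a group of translations that cubes the $k$-dimensional ball is exactly $k+2$, whether or not the pieces are required to be Borel. We have not been able to decide whether rank $k+2$ suffices for all the sets in Theorem~\ref{MU_thm}. In Section~\ref{rough_section} we show that any bound independent of $\alpha$ would prove a version of the arithmetic Kakeya conjecture for multidimensional progressions.

The passage from discrepancy estimates to Borel pieces is taken from \cite{MU} without change. Our work goes into the estimates. When $d=2$, we must count the points of $A$ among $N^2$ points of an orbit with error $O(N^{1-\epsilon})$, uniformly in the starting point. This is less than the square root of the number of points. After cutting $A$ into layers along its boundary, such a bound is easy to prove for a \emph{random} starting point. The difficulty is to treat all starting points at once.

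To do this, we view the count as a lattice point problem in $\R^{n}$, where $n=k+d$. Let $L'$ be a lattice and let $p$ be a prime. The lattices containing $L'$ with index $p$ correspond to the directions in $p^{-1}L'/L'\cong\F_p^n$. If many of them had a bad translate, then the bad translates of $L'$ would form a Kakeya set in $\F_p^n$. Such sets are large, by the theorem of Dvir \cite{Dv} in the maximal form due to Ellenberg, Oberlin, and Tao \cite{EOT}. This contradicts the estimate for a random translate. The idea of combining Kakeya bounds with pairwise independence to control all cosets of a subspace is due to Dhar and Dvir \cite{DD}. It was carried over to random lattices by Ordentlich, Regev, and Weiss \cite{ORW}, in their work on smooth coverings by convex bodies of large dimension (see also \cite{Lu}). What we add is a version in fixed dimension whose error is governed by the $L^2$ size of a smooth function, and so becomes small on thin boundary layers. This is Proposition~\ref{lattice_prop}, and it gives the first term in \eqref{range}.

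The second term has a separate and shorter proof, given in Section~\ref{moment_section}. There each new translation doubles the exponent of the $L^q$ norm that we control. This resembles Bourgain's proof \cite{B} that a set in $\R^m$ containing a plane of dimension about $\log_2m$ in every direction has positive measure.

\section{Preliminaries}\label{prelim_section}

Fix $k\geq1$ and $d\geq2$, and put $n=k+d$. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on the dimensions, the sets, and other data that have been fixed, but never on a scale or on a starting point. We put $\ee(t)=\exp(2\pi\sqrt{-1}\,t)$ and $\widehat F(\xi)=\int F(x)\ee(-\xi\cdot x)\,dx$. Let $R_N=\{0,\ldots,N-1\}^d$.

We record $v_1,\ldots,v_n\in\R^k$ as a pair $(\Lambda,U)$, where $\Lambda$ is the matrix with columns $v_1,\ldots,v_k$ and $U$ is the matrix with columns $v_{k+1},\ldots,v_n$. We always assume that $\Lambda$ is invertible. Then $\Z^d$ acts on the torus $\T_\Lambda=\R^k/\Lambda\Z^k$ by $\gamma\cdot x=x+U\gamma$. All tori carry their Haar probability measure. If $h$ is a bounded Borel function on $\R^k$ with bounded support, we let
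\[h^\Lambda(x)=\sum_{m\in\Z^k}h(x+\Lambda m).\]
This is a bounded function on $\T_\Lambda$ with mean $|\det\Lambda|^{-1}\int h$.

We use the following result of Marks and Unger. It is what their proof of Theorem~\ref{MU_thm} establishes, since the hypothesis on the boundaries serves there only to obtain \eqref{disc_hyp}. A linear change of coordinates identifies $\T_\Lambda$ with their torus $\R^k/\Z^k$.

\begin{thm}[{\cite[Section 6]{MU}}]\label{flow_thm}
Suppose that $d\geq2$ and that the above action of $\Z^d$ on $\T_\Lambda$ is free. Let $A_1,A_2\subset\T_\Lambda$ be Borel sets of the same measure $a>0$. Suppose that there are $M,\epsilon>0$ such that
\begin{equation}\label{disc_hyp}
\left|N^{-d}|(R_N\cdot x)\cap A_i|-a\right|\leq MN^{-1-\epsilon}
\end{equation}
for $i=1,2$, all $x\in\T_\Lambda$, and all $N\geq1$. Then $A_1$ and $A_2$ are equidecomposable under this action using Borel pieces.
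\end{thm}

Sections~\ref{box_section}--\ref{main_proof_section} prove the following replacement for Laczkovich's discrepancy lemma.

\begin{thm}\label{disc_thm}
Let $0<\alpha\leq1$, let $A\subset\R^k$ be a bounded Borel set with $\Delta(\partial A)\leq k-\alpha$, and assume \eqref{range}. Put
\begin{equation}\label{f_def}
f=\chi_A^\Lambda-\frac{\lambda(A)}{|\det\Lambda|}.
\end{equation}
Then for almost every $(\Lambda,U)$ there are $M,\epsilon>0$ such that
\[\Bigl|N^{-d}\sum_{\gamma\in R_N}f(x+U\gamma)\Bigr|\leq MN^{-1-\epsilon}\]
for all $x\in\T_\Lambda$ and all $N\geq1$.
\end{thm}

Fix such a set $A$. Since the inequality \eqref{range} is strict, we may decrease $\alpha$ slightly and assume that the $\delta$-neighborhood of $\partial A$ has measure $O(\delta^\alpha)$ for $0<\delta\leq4$.

We now cut $A$ into smooth layers. For $j\geq0$, choose a smooth function $b_j\colon\R^k\to[0,1]$ which equals $1$ on the $2^{-j}$-neighborhood of $\partial A$, vanishes outside the $2^{1-j}$-neighborhood, and satisfies $|\partial^\kappa b_j|\lesssim2^{j|\kappa|}$ for multi-indices $\kappa$ with $|\kappa|\leq n$. One obtains $b_j$ by mollifying the characteristic function of an intermediate neighborhood. Note that $b_j\leq b_{j-1}$. Let
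\[h_0=\chi_A(1-b_0),\qquad h_j=\chi_A(b_{j-1}-b_j)\quad(j\geq1).\]
These functions are smooth, because the second factors vanish near $\partial A$. We call $h_j$ and $b_j$ the \emph{atoms of scale $2^{-j}$}. All atoms are supported in one fixed cube, and an atom $h$ of scale $\delta$ satisfies
\begin{equation}\label{atom}
0\leq h\leq1,\qquad\lambda(\supp h)\lesssim\delta^\alpha,\qquad|\partial^\kappa h|\lesssim\delta^{-|\kappa|}\quad(|\kappa|\leq n).
\end{equation}
Let $\mathcal H_J=\{h_0,\ldots,h_J,b_J\}$. We have $0\leq\chi_A-(h_0+\cdots+h_J)\leq b_J$. Hence any two locally finite positive measures $\mu,\mu'$ on $\R^k$ satisfy
\begin{equation}\label{bracket}
|\mu(A)-\mu'(A)|\leq\int b_J\,d\mu'+\sum_{h\in\mathcal H_J}\left|\int h\,d\mu-\int h\,d\mu'\right|.
\end{equation}

\section{From arbitrary averages to boxes}\label{box_section}

The lattice argument will give estimates for weighted averages, with weights that we do not get to choose. In this section we show that this is enough.

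Let $\Z^d$ act on a set $X$, and let $f\colon X\to\R$ be bounded. For a finitely supported $\nu\colon\Z^d\to\R$, put $(\nu*f)(x)=\sum_\gamma\nu(\gamma)f(\gamma\cdot x)$. This is compatible with convolution on $\Z^d$, and $\|\nu*f\|_\infty\leq\|\nu\|_1\|f\|_\infty$. Let $e_1,\ldots,e_d$ be the standard basis of $\Z^d$, and let $\sigma_N$ be the uniform probability measure on $R_N$. Consider the following two conditions.

\begin{enumerate}
\item[(I)] There are $C>0$ and $\beta\in(0,1)$ such that $|\sum_{0\leq l<N}f((le_i)\cdot x)|\leq CN^{1-\beta}$ for all $i$, $x$, and $N$.
\item[(II)] There are $C>0$ and $\eta\in(0,1)$ such that for every large $j$, some probability measure $\nu_j$ on $\{\gamma:|\gamma|_\infty\leq C2^j\}$ satisfies $\|\nu_j*f\|_\infty\leq C2^{-j(1+\eta)}$.
\end{enumerate}

\begin{lemma}\label{box_lemma}
If $d\geq2$ and \textup{(I)} and \textup{(II)} hold, then $\|\sigma_N*f\|_\infty\lesssim N^{-1-\beta\eta/2}$.
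\end{lemma}

\begin{proof}
We may assume that $N$ is large. Write $\sigma=\sigma_N$, let $j_0=\lfloor\frac\beta2\log_2N\rfloor$, and let $\rho_j=\nu_{j_0}*\cdots*\nu_j$ for $j\geq j_0$. Convolution is commutative, so $\|\rho_j*f\|_\infty\leq C2^{-j(1+\eta)}$. This tends to $0$, and therefore
\[\sigma*f=(\sigma-\sigma*\nu_{j_0})*f+\sum_{j\geq j_0}(\sigma-\sigma*\nu_{j+1})*(\rho_j*f).\]
Since $\|\sigma-\sigma*\nu_{j+1}\|_1\lesssim2^j/N$, the series is $O(N^{-1}2^{-j_0\eta})=O(N^{-1-\beta\eta/2})$.

It remains to bound the first term. Let $\sigma^\gamma$ be the translate of $\sigma$ by $\gamma$. Then $N^d(\sigma-\sigma^{e_i})$ is the difference of the characteristic functions of two $(d-1)$-dimensional boxes. As $d\geq2$, each of them is a disjoint union of $N^{d-2}$ segments of length $N$ in a coordinate direction. So (I) gives $\|(\sigma-\sigma^{e_i})*f\|_\infty\lesssim N^{-1-\beta}$. Summing along a path from $0$ to $\gamma$, we get $\|(\sigma-\sigma^\gamma)*f\|_\infty\lesssim|\gamma|_\infty N^{-1-\beta}$. Averaging over $\gamma$ with respect to $\nu_{j_0}$ shows that the first term is $O(N^{-1-\beta/2})$.
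\end{proof}

\section{Averaging one direction at a time}\label{moment_section}

In this section $\Lambda$ is fixed, and constants may depend on it. For $u\in\T_\Lambda$ and a function $g$ on $\T_\Lambda$, let
\[T_ug(x)=\frac1N\sum_{l=0}^{N-1}g(x+lu).\]

\begin{lemma}\label{moment_lemma}
Let $h$ be an atom of scale $\delta$, where $\delta^\alpha\geq N^{-2}$, and let $g$ be $h^\Lambda$ minus its mean. Let $u_1,\ldots,u_r$ be independent and uniform in $\T_\Lambda$. Then for each fixed $r,i\geq1$,
\[\E\|T_{u_1}\cdots T_{u_r}g\|_\infty^2\lesssim\delta^{\alpha-2^{1-i}k}N^{i-1-r}.\]
\end{lemma}

\begin{proof}
If $x$ and $u$ are independent and uniform and $l\neq l'$, then $(x+lu,x+l'u)$ is uniform on $\T_\Lambda^2$. So for a bounded real function $G$ with mean zero,
\begin{equation}\label{second_moment}
\E_u\|T_uG\|_2^2=N^{-1}\|G\|_2^2.
\end{equation}
For $q\geq1$, the triangle inequality gives
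\[\|T_uG\|_{2q}^2=\|(T_uG)^2\|_q\leq N^{-2}\sum_{l,l'}\|G(\cdot+lu)\,G(\cdot+l'u)\|_q.\]
The terms with $l=l'$ equal $\|G\|_{2q}^2$. By Jensen's inequality and the independence just noted, each other term has expectation at most $\|G\|_q^2$. Thus
\begin{equation}\label{doubling}
\E_u\|T_uG\|_{2q}^2\leq\|G\|_q^2+N^{-1}\|G\|_{2q}^2.
\end{equation}

Now let $G=\delta^{|\kappa|}\partial^\kappa g$ with $|\kappa|\leq k$. This function has mean zero, and by \eqref{atom} it satisfies $\|G\|_\infty\lesssim1$ and $\|G\|_2^2\lesssim\delta^\alpha$. Put $a(r,i)=\E\|T_{u_1}\cdots T_{u_r}G\|_{2^i}^2$. We claim that
\begin{equation}\label{induction}
a(r,i)\lesssim\delta^\alpha N^{i-1-r}\qquad(r\geq0,\ i\geq1).
\end{equation}
For $i=1$ this follows from \eqref{second_moment}. For $r=0$ we have $a(0,2)\lesssim\delta^{\alpha/2}\leq\delta^\alpha N$, and $a(0,i)\lesssim1\leq\delta^\alpha N^2$ when $i\geq3$. The other cases follow by induction on $r$, since \eqref{doubling} gives
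\[a(r+1,i+1)\leq a(r,i)+N^{-1}a(r,i+1).\]

Finally, for $q\geq2$, Sobolev's inequality on cubes of side $\delta$ shows that every smooth function $H$ on $\T_\Lambda$ satisfies
\[\|H\|_\infty\lesssim\delta^{-k/q}\sum_{|\kappa|\leq k}\delta^{|\kappa|}\|\partial^\kappa H\|_q.\]
Apply this with $q=2^i$ and $H=T_{u_1}\cdots T_{u_r}g$. The operators $T_u$ commute with derivatives, so \eqref{induction} finishes the proof.
\end{proof}

\begin{lemma}\label{log_lemma}
For almost every $(\Lambda,U)$, the function $f$ of \eqref{f_def} satisfies \textup{(I)}. If $k/\alpha<2^{d-2}$, then for almost every $(\Lambda,U)$ it also satisfies \textup{(II)}.
\end{lemma}

\begin{proof}
Fix $\Lambda$, and let the columns $u_1,\ldots,u_d$ of $U$ be independent and uniform in $\T_\Lambda$. For an atom $h$, write $g_h$ for $h^\Lambda$ minus its mean. By \eqref{bracket}, if $T$ is a product of operators $T_{u_i}$, then for every $J$
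\begin{equation}\label{majorant}
\|Tf\|_\infty\lesssim2^{-J\alpha}+\sum_{h\in\mathcal H_J}\|Tg_h\|_\infty.
\end{equation}
The right side is a continuous function of $(\Lambda,U)$. We will bound it almost surely for each $\Lambda$, and Fubini's theorem then gives the lemma.

For (I), take $T=T_{u_i}$ and let $J$ be largest with $2^{-J}\geq N^{-1/(2k)}$. Lemma~\ref{moment_lemma}, with both of its parameters equal to $1$, gives $\E\|Tg_h\|_\infty\lesssim N^{-1/4}$ for $h\in\mathcal H_J$. So the right side of \eqref{majorant} has expectation $O(N^{-\alpha/(2k)}+N^{-1/4}\log N)$. Put $\beta=\alpha/(5k)$. By Markov's inequality and the Borel--Cantelli lemma, the right side is almost surely $O(N^{-\beta})$ as $N$ runs through the powers of $2$. Splitting an arbitrary segment into segments whose lengths are distinct powers of $2$ gives (I).

For (II), note that $k/\alpha<2^{d-2}$ forces $d\geq3$. Take $T=T_{u_1}\cdots T_{u_d}$, so that $Tf=\sigma_N*f$. Apply Lemma~\ref{moment_lemma} with $r=d$ and $i=d-2$. For an atom of scale $N^{-\theta}$ with $\theta\leq2/\alpha$, we get
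\[\E\|Tg_h\|_\infty^2\lesssim N^{\theta(2^{3-d}k-\alpha)-3}.\]
The exponent is an affine function of $\theta$, and it is less than $-2$ both at $\theta=0$ and at $\theta=1/\alpha$. So for some $\epsilon\in(0,1)$ it is at most $-2-4\epsilon$ on $[0,(1+\epsilon)/\alpha]$. Let $J$ be largest with $2^{-J}\geq N^{-(1+\epsilon)/\alpha}$. Then the right side of \eqref{majorant} has expectation $O(N^{-1-\epsilon})$. As before, it is almost surely $O(N^{-1-\epsilon/2})$ along the powers of $2$. This is (II) with $\nu_j=\sigma_{2^j}$.
\end{proof}

\section{Counting the points of a random lattice}\label{lattice_section}

Constants in this section depend only on $n\geq3$. The space of lattices in $\R^n$ of covolume $K$ has a unique $\mathrm{SL}_n(\R)$-invariant probability measure $\mu_K$. We call a lattice with this distribution a \emph{random lattice of covolume $K$}. By uniqueness, the dual $L^*$ of a random lattice $L$ is random, and so is its image under a fixed invertible linear map. We need four further facts.

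The first is Siegel's mean value theorem \cite{S}: if $L$ is random of covolume $K$ and $G\geq0$ is Borel, then
\begin{equation}\label{siegel}
\E\sum_{v\in L\setminus\{0\}}G(v)=K^{-1}\int G.
\end{equation}

The second is the transference theorem \cite{Ba}: the covering radius of $L$, multiplied by the length of a shortest nonzero vector of $L^*$, is $O(1)$. Applying \eqref{siegel} to $L^*$, we see that a random lattice of covolume at most $1$ has covering radius greater than $r$ with probability $O(r^{-n})$.

The third concerns pairs $L'\subset L$, where $L$ has covolume $K$ and $L'$ has prime index $p$ in $L$. The group $\mathrm{SL}_n(\R)$ acts transitively on such pairs, so they carry only one invariant probability measure. Hence the following two procedures give the same \emph{random pair}. We may choose $L$ at random and then choose $L'$ uniformly among its sublattices of index $p$. Or we may choose $L'$ at random with covolume $pK$ and then choose $L$ uniformly among the lattices containing it with index $p$.

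The fourth is the Kakeya maximal inequality \cite[Theorem 1.3]{EOT}, applied to a characteristic function.

\begin{thm}[Ellenberg, Oberlin, and Tao]\label{kakeya_thm}
Let $Y\subset\F_p^n$. Among all directions in $\F_p^n$, the proportion for which some line in that direction has at least $p/2$ points in $Y$ is $O(|Y|/p^n)$.
\end{thm}

For $F\in C_c^\infty(\R^n)$ and a lattice $L$, let $\|F\|_{H^n}^2=\sum_{|\kappa|\leq n}\|\partial^\kappa F\|_2^2$ and
\[Z_LF(x)=\sum_{v\in L}F(x+v)-\frac{1}{\covol(L)}\int F.\]
By Poisson summation,
\begin{equation}\label{poisson}
Z_LF(x)=\frac1{\covol(L)}\sum_{\xi\in L^*\setminus\{0\}}\widehat F(\xi)\,\ee(\xi\cdot x).
\end{equation}

\begin{prop}\label{lattice_prop}
Let $F\colon\R^n\to[0,1]$ be smooth and supported in a box $\Omega$. Let $L$ be a random lattice of covolume $K$, and put
\[V=\frac1K\left(\int F+\|F\|_{H^n}^2\right),\qquad P=\max\left\{1,\ K^{1/(n-1)},\ (\lambda(\Omega)/K)^{1/n}\right\}.\]
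Then for every $\tau\geq1$, with probability $1-O(1/\tau)$ we have
\[\|Z_LF\|_\infty\lesssim\tau^2\min\left\{(KV)^{1/2},\ (PV)^{1/2}+P\right\}.\]
\end{prop}

\begin{proof}
We may assume that $F\neq0$. By \eqref{poisson} and \eqref{siegel},
\[\E\|Z_LF\|_\infty\leq\|\widehat F\|_1\lesssim\|F\|_{H^n}\leq(KV)^{1/2}.\]
So the first bound follows from Markov's inequality.

For the second, choose a prime $p$ with $\tau P\leq p\leq2\tau P$, and put $t=\tau(V/p)^{1/2}$. Let $L'\subset L$ be a random pair of index $p$, and let
\[Y=\{y\in\R^n/L':|Z_{L'}F(y)|>t\}.\]
Each translate of $L$ consists of $p$ points of $\R^n/L'$. Call the pair \emph{heavy} if some translate of $L$ has at least $p/2$ of these points in $Y$.

\smallskip
\emph{Step 1: the pair is heavy with probability $O(1/\tau)$.} We choose $L'$ first. Let $r=\tau^{1/n}$, and let $Y^+$ be the set of $y\in\R^n/L'$ such that $y+w\in Y$ for some $|w|\leq r$. Write $|Y^+|$ for its normalized Haar measure. Covering the ball of radius $r$ by unit cubes and using Sobolev's inequality on each, we obtain
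\[\sup_{|w|\leq r}|Z_{L'}F(y+w)|^2\lesssim\sum_{|\kappa|\leq n}\int_{|w|\leq r+n}|\partial^\kappa Z_{L'}F(y+w)|^2\,dw.\]
Integrate over $y$, and use \eqref{poisson} and Parseval's identity. This gives
\[|Y^+|\lesssim\frac{r^n}{t^2(pK)^2}\sum_{|\kappa|\leq n}\ \sum_{\xi\in(L')^*\setminus\{0\}}|\widehat{\partial^\kappa F}(\xi)|^2.\]
The lattice $(L')^*$ is random of covolume $1/(pK)$. So \eqref{siegel} yields
\begin{equation}\label{small_set}
\E|Y^+|\lesssim\frac{r^n\|F\|_{H^n}^2}{t^2pK}\leq\frac{\tau V}{t^2p}=\frac1\tau.
\end{equation}

The lattice $p^{-1}L'$ has covolume $p^{1-n}K\leq1$. Hence, outside an event of probability $O(1/\tau)$, its covering radius is at most $r$. Fix an $L'$ for which this holds. For $y\in\R^n/L'$, consider the set $X_y=(y+p^{-1}L')/L'$. It is an affine space of dimension $n$ over $\F_p$, and its directions correspond bijectively to the lattices $L$ that contain $L'$ with index $p$.

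Suppose that $L'\subset L$ is heavy, as witnessed by $x+L$. There is $w$ with $|w|\leq r$ and $x+w\in y+p^{-1}L'$. Then $(x+w+L)/L'$ is a line of $X_y$ in the direction of $L$, and at least $p/2$ of its points are in $Y^+$. By Theorem~\ref{kakeya_thm}, the proportion of $L$ for which the pair is heavy is therefore $O(|Y^+\cap X_y|/p^n)$. This is true for every $y$, and averaging over $y$ shows that the proportion is $O(|Y^+|)$. Step 1 now follows from \eqref{small_set}.

\smallskip
\emph{Step 2: a bad translate of $L$ makes many pairs heavy.} Now we choose $L$ first. By \eqref{siegel}, the probability that $pL$ has a nonzero point in $\Omega-\Omega$ is at most $2^n\lambda(\Omega)/(p^nK)=O(1/\tau)$. Fix an $L$ for which there is no such point. Let $s_0=K^{-1}\int F$. Suppose that for some $x$, the sum $s=\sum_{v\in L}F(x+v)$ satisfies
\begin{equation}\label{bad}
|s-s_0|>pt+(8ps)^{1/2}.
\end{equation}
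We claim that at least half of the sublattices $L'$ of index $p$ form a heavy pair with $L$.

For $c\in L/pL$, let $a_c=\sum_{v\in c}F(x+v)$. At most one term of this sum is nonzero, so $0\leq a_c\leq1$. Choose a linear map $\ell\colon L/pL\to\F_p$ and an element $b\in\F_p$ independently and uniformly, and let $s'=\sum_{\ell(c)=b}a_c$. The events $\ell(c)=b$ are pairwise independent and have probability $1/p$. Hence
\[\E(s'-s/p)^2\leq p^{-1}\sum_ca_c^2\leq s/p.\]
Conditioning on $\ell\neq0$ at most doubles this expectation. After conditioning, $\ell$ determines a uniform sublattice $L'$ of index $p$, and $s'$ is the sum of $F$ over a uniformly chosen one of the $p$ cosets of $L'$ in $x+L$. By Markov's inequality,
\[|s'-s/p|\leq(8s/p)^{1/2}\]
with probability at least $3/4$. So for at least half of the $L'$, this inequality holds for at least half of the cosets. By \eqref{bad} each such coset has $|s'-s_0/p|>t$, which says that it belongs to $Y$. This proves the claim.

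\smallskip
By the two steps, with probability $1-O(1/\tau)$ the inequality \eqref{bad} fails for every $x$. In that case $D=|s-s_0|=|Z_LF(x)|$ satisfies
\[D\leq pt+(8ps_0)^{1/2}+(8pD)^{1/2}\leq pt+(8ps_0)^{1/2}+D/2+4p.\]
Since $pt=\tau(pV)^{1/2}$ and $s_0\leq V$, we get $D\lesssim\tau(pV)^{1/2}+p$. As $p\leq2\tau P$, this is the second bound.
\end{proof}

\section{Constructing averages from lattices}\label{average_section}

Throughout this section we assume that
\begin{equation}\label{first_range}
k/\alpha<(d-1)n+1.
\end{equation}
Fix a smooth function $\psi\colon\R^d\to[0,1]$ with compact support and $\int\psi=1$. We write points of $\R^n$ as $(y,z)$, where $y\in\R^k$ and $z\in\R^d$.

\begin{lemma}\label{cut_lemma}
There is $\epsilon\in(0,1)$ with the following property. Let $I\subset(0,\infty)$ be compact and let $N\geq2$. Then there is a Borel set $\mathcal B_N$ of lattices, with $\mu_c(\mathcal B_N)\lesssim N^{-\epsilon}\log N$ for all $c\in I$, such that every lattice $L\notin\mathcal B_N$ with covolume in $I$ satisfies
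\begin{equation}\label{cut}
\sum_{(y,z)\in x+L}\chi_A(y)\psi(z/N)=\frac{\lambda(A)N^d}{\covol(L)}+O(N^{d-1-\epsilon})
\end{equation}
for all $x\in\R^n$. The constants may depend on $I$.
\end{lemma}

\begin{proof}
Let $h$ be an atom of scale $\delta=N^{-\theta}$, and let $L$ be random of covolume $c\in I$. We apply Proposition~\ref{lattice_prop} to $F(y,z)=h(\delta y)\psi(z)$ and to the image of $L$ under $(y,z)\mapsto(y/\delta,z/N)$. By \eqref{atom}, we have $\int F+\|F\|_{H^n}^2\lesssim\delta^{\alpha-k}$, and we can take $\lambda(\Omega)\asymp\delta^{-k}$. Hence
\[K\asymp N^{k\theta-d},\qquad V\lesssim N^{d-\alpha\theta},\qquad P\asymp N^{\zeta(\theta)},\]
where $\zeta(\theta)=\max\{(k\theta-d)/(n-1),\,d/n\}$. So with probability $1-O(1/\tau)$,
\begin{equation}\label{atom_count}
\sup_x\Bigl|\sum_{(y,z)\in x+L}h(y)\psi(z/N)-\frac{N^d}{c}\int h\Bigr|\lesssim\tau^2N^{\omega(\theta)},
\end{equation}
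where
\[\omega(\theta)=\min\left\{\frac{(k-\alpha)\theta}2,\ \max\left\{\frac{\zeta(\theta)+d-\alpha\theta}2,\ \zeta(\theta)\right\}\right\}.\]

We claim that $\omega(\theta)<d-1$ for $0\leq\theta\leq1/\alpha$. Define $\theta_0$ by $k\theta_0-d=d/n$. Then
\begin{equation}\label{corner}
d/n<d-2+\alpha\theta_0.
\end{equation}
For $d\geq3$ this holds because $d/n<1$. For $d=2$ we have $\theta_0=2(n+1)/(nk)$, and \eqref{corner} is the same as \eqref{first_range}. We can rewrite \eqref{corner} as $(k-\alpha)\theta_0/2<d-1$, which proves the claim for $\theta\leq\theta_0$.

Now suppose that $\theta_0\leq\theta\leq1/\alpha$. The inequality
\[(k\theta-d)/(n-1)<d-2+\alpha\theta\]
holds at $0$, and by \eqref{first_range} it holds at $1/\alpha$. Both sides are affine, so it holds at $\theta$. Together with \eqref{corner} this gives $\zeta(\theta)<d-2+\alpha\theta\leq d-1$. So both entries of the maximum in $\omega(\theta)$ are less than $d-1$, and the claim follows.

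Since $\omega$ is continuous, there is $\epsilon\in(0,1)$ such that $\omega\leq d-1-4\epsilon$ on $[0,(1+\epsilon)/\alpha]$. Let $\tau=N^\epsilon$, and let $J$ be largest with $2^{-J}\geq N^{-(1+\epsilon)/\alpha}$. Let $\mathcal B_N$ be the set of lattices for which \eqref{atom_count} fails for one of the $O(\log N)$ atoms in $\mathcal H_J$. It has the required measure. For $L\notin\mathcal B_N$, apply \eqref{bracket} to $\mu'=c^{-1}N^d\lambda$ and the measure $\mu$ obtained by putting mass $\psi(z/N)$ at $y$ for each $(y,z)\in x+L$. The error is $O(N^d2^{-J\alpha}+N^{d-1-2\epsilon}\log N)=O(N^{d-1-\epsilon})$.
\end{proof}

\begin{lemma}\label{lattice_average_lemma}
Under the assumption \eqref{first_range}, the function $f$ of \eqref{f_def} satisfies \textup{(II)} for almost every $(\Lambda,U)$.
\end{lemma}

\begin{proof}
It is enough to consider $(\Lambda,U)$ in a fixed compact set $\mathcal K$ on which $\Lambda$ is invertible. Let $\mathcal W$ be a small closed ball around the identity in the space of $d\times d$ matrices. For $W\in\mathcal W$ and a $d\times k$ matrix $S$ with entries in $[-1,1]$, put
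\[g=\begin{pmatrix}\Lambda&U\\S\Lambda&SU+W\end{pmatrix},\qquad L=g\Z^n.\]
Then $\covol(L)=|\det\Lambda\det W|$ stays in a compact interval $I\subset(0,\infty)$.

The entries of $(\Lambda,U,S,W)$ are smooth coordinates on an open subset of $\mathrm{GL}_n(\R)$. On our compact parameter set, Lebesgue measure in these coordinates is comparable to Haar measure. This set is covered by finitely many open sets on which $g\mapsto g\Z^n$ is injective. Hence the image of Lebesgue measure under $(\Lambda,U,S,W)\mapsto L$ is at most a constant multiple of $\int_I\mu_c\,dc$. By Lemma~\ref{cut_lemma}, the parameters with $L\in\mathcal B_N$ form a set of measure $O(N^{-\epsilon}\log N)$.

Let $\eta=\epsilon/(2kd)$. Call $(S,W)$ \emph{admissible} if $W\in\mathcal W$ and all entries of $S$ have absolute value at most $N^{-\eta}$. The admissible pairs have measure $\asymp N^{-\epsilon/2}$. By Fubini's theorem, for all $(\Lambda,U)\in\mathcal K$ outside a set of measure $O(N^{-\epsilon/2}\log N)$, some admissible pair has $L\notin\mathcal B_N$. By the Borel--Cantelli lemma, almost every $(\Lambda,U)\in\mathcal K$ has such a pair for $N=2^j$ whenever $j$ is large.

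Fix these data, let $y_0\in\R^k$, and take $x=(y_0,Sy_0)$ in \eqref{cut}. The points of $x+L$ are
\[(y,\,Sy+W\gamma),\qquad\text{where } y=y_0+\Lambda m+U\gamma,\quad m\in\Z^k,\ \gamma\in\Z^d.\]
If $y\in A$, then $|Sy|\lesssim N^{-\eta}$, and so $\psi((Sy+W\gamma)/N)$ differs from $\psi(W\gamma/N)$ by $O(N^{-1-\eta})$. There are $O(N^d)$ pairs $(m,\gamma)$ for which $y\in A$ and one of these two values is nonzero. Therefore
\[\sum_{\gamma\in\Z^d}\psi(W\gamma/N)\,\chi_A^\Lambda(y_0+U\gamma)=\frac{\lambda(A)}{|\det\Lambda|}\cdot\frac{N^d}{|\det W|}+O(N^{d-1-\eta}).\]
Poisson summation gives $\sum_\gamma\psi(W\gamma/N)=N^d/|\det W|+O(1)$, uniformly in $W\in\mathcal W$. Let $\nu_j$ be the probability measure proportional to $\gamma\mapsto\psi(W\gamma/N)$. It is supported where $|\gamma|_\infty\lesssim2^j$, and since $d\geq2$ the last two estimates give $\|\nu_j*f\|_\infty\lesssim2^{-j(1+\eta)}$.
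\end{proof}

\section{Proof of Theorem~\ref{main_thm}}\label{main_proof_section}

\begin{proof}[Proof of Theorem~\ref{disc_thm}]
Condition (I) holds almost everywhere by Lemma~\ref{log_lemma}. By \eqref{range}, one of Lemmas~\ref{log_lemma} and~\ref{lattice_average_lemma} shows that (II) holds almost everywhere. Now apply Lemma~\ref{box_lemma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
For almost every $(\Lambda,U)$, the vectors $v_1,\ldots,v_n$ are linearly independent over $\mathbb Q$, and the conclusion of Theorem~\ref{disc_thm} holds for both $A$ and $B$ at $(Q\Lambda,U)$ for every positive integer $Q$. Fix such a pair. Take $Q$ so large that the projection $\R^k\to\T_{Q\Lambda}$ is injective on $A\cup B$. Then $\chi_A^{Q\Lambda}$ and $\chi_B^{Q\Lambda}$ are the characteristic functions of the images of $A$ and $B$. These images are Borel sets of the same positive measure, and the action of $\Z^d$ on $\T_{Q\Lambda}$ is free. So Theorem~\ref{flow_thm} gives an equidecomposition of the images with Borel pieces.

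This equidecomposition lifts to a Borel bijection $\varphi\colon A\to B$ with
\[\varphi(x)-x=Q\Lambda m(x)+U\gamma(x),\qquad m(x)\in\Z^k,\ \gamma(x)\in\Z^d,\]
where $\gamma(x)$ takes finitely many values. As $A$ and $B$ are bounded, $m(x)$ also takes finitely many values. The level sets of $\varphi(x)-x$ are the required pieces.

The choices of $d$ in (1) and (2) make the first term of the maximum in \eqref{range} larger than $k/\alpha$. The choice in (3) does the same for the second term.
\end{proof}

\begin{remark}
The construction of Unger, Varadarajan, and Weilacher also starts from a free action satisfying \eqref{disc_hyp}; see \cite[Section 2.3]{UVW}. So it can be used in place of Theorem~\ref{flow_thm}. For a closed ball and a closed cube, it then gives pieces that are both $F_\sigma$ and $G_\delta$, with a group of rank $k+2$.
\end{remark}

\section{The ball and the cube}\label{lower_section}

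In this section $\|t\|$ is the distance from $t\in\R$ to $\Z$. The first part of the argument, which combines a Banach measure with Dirichlet's theorem, goes back to Laczkovich \cite{L93}.

\begin{proof}[Proof of Theorem~\ref{lower_thm}]
Let $A$ be the ball and $B$ the cube. Suppose that $A$ is partitioned into sets $A_1,\ldots,A_l$ such that the sets $A_i+t_i$ partition $B$, and that all $t_i$ lie in a group generated by $k+1$ vectors $w_0,\ldots,w_k$. Let $\mu$ be a finitely additive translation invariant extension of $\lambda$ to all subsets of $\R^k$ (see \cite{W}). Then
\[\widehat{\chi_A}(\xi)-\widehat{\chi_B}(\xi)=\sum_i\bigl(1-\ee(-\xi\cdot t_i)\bigr)\int_{A_i}\ee(-\xi\cdot x)\,d\mu(x),\]
and so
\begin{equation}\label{fourier}
|\widehat{\chi_A}(\xi)-\widehat{\chi_B}(\xi)|\lesssim\max_i\|\xi\cdot w_i\|.
\end{equation}

There are arbitrarily large $\xi$ with $\max_i\|\xi\cdot w_i\|\lesssim|\xi|^{-k}$. If the $w_i$ do not span $\R^k$, take $\xi$ orthogonal to all of them. Otherwise we may assume that $w_1,\ldots,w_k$ is a basis. By Dirichlet's theorem, for each $Q\geq1$ the dual of the lattice they generate has a nonzero element $\xi$ with $|\xi|\lesssim Q$ and $\|\xi\cdot w_0\|\leq Q^{-k}$. Either these $\xi$ are unbounded, or one of them has $\xi\cdot w_0\in\Z$ and we take its multiples.

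Choose coordinates so that $A$ has center $0$ and radius $R$, and $B$ has center $c$ and edges of length $s$ parallel to the axes. Fix a small $\epsilon>0$. By Dirichlet's theorem on simultaneous approximation, we may multiply each of our $\xi$ by a positive integer, bounded in terms of $\epsilon$ and $k$, to arrange that
\[\|R|\xi|\|,\quad\|c\cdot\xi\|,\quad\|s\xi_1/2\|,\ \ldots,\ \|s\xi_k/2\|\]
are all at most $\epsilon$. Write $M=|\xi|$. By \eqref{fourier},
\begin{equation}\label{three}
|\widehat{\chi_A}(j\xi)-\widehat{\chi_B}(j\xi)|\leq C_\epsilon M^{-k}\qquad(j=1,2,3).
\end{equation}
Below, $j\in\{1,2,3\}$, the implied constants do not depend on $\epsilon$, and $M$ is large in terms of $\epsilon$.

We have $\widehat{\chi_B}(\xi)=\ee(-c\cdot\xi)\prod_i\sin(\pi s\xi_i)/(\pi\xi_i)$. If $\phi$ is within $O(\epsilon)$ of $2\pi\Z$, then $\sin j\phi=j(1+O(\epsilon))\sin\phi$. Hence
\[\widehat{\chi_B}(j\xi)=(1+O(\epsilon))\,\widehat{\chi_B}(\xi).\]
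For the ball, $\widehat{\chi_A}(\xi)=(R/M)^{k/2}J_{k/2}(2\pi RM)$. Put $\phi=2\pi RM$ and $\vartheta=(k+1)\pi/4$. The standard expansion of the Bessel function gives, for a constant $c_0>0$,
\[\widehat{\chi_A}(j\xi)=c_0(jM)^{-\frac{k+1}2}\left(\cos(j\phi-\vartheta)-\frac{k^2-1}{16\pi RjM}\sin(j\phi-\vartheta)+O(M^{-2})\right).\]

Suppose first that $\cos\vartheta\neq0$. Then
\[\widehat{\chi_A}(j\xi)=(1+O(\epsilon))\,j^{-\frac{k+1}2}X,\qquad\text{where }|X|\asymp M^{-\frac{k+1}2}.\]
Regard \eqref{three} for $j=1,2$ as a linear system in $X$ and $-\widehat{\chi_B}(\xi)$. Its matrix is within $O(\epsilon)$ of a fixed invertible matrix. So if $\epsilon$ is small enough, then $|X|\lesssim C_\epsilon M^{-k}$. This is false for large $M$, because $k\geq2$.

Suppose next that $\cos\vartheta=0$. Then $k\equiv1\pmod4$, so $k\geq5$. Now $\cos(j\phi-\vartheta)=\pm\sin j\phi$ and $\sin(j\phi-\vartheta)=\mp\cos j\phi$. Therefore
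\[\widehat{\chi_A}(j\xi)=(1+O(\epsilon))\,j^{-\frac{k-1}2}X'+(1+O(\epsilon))\,j^{-\frac{k+3}2}X,\]
where $X'$ and $X$ do not depend on $j$, and $|X|\asymp M^{-(k+3)/2}$. A nontrivial real combination of three distinct powers of $j$ has at most two positive zeros. So the matrix with rows $(j^{-(k-1)/2},j^{-(k+3)/2},1)$ for $j=1,2,3$ is invertible. As before, \eqref{three} gives $|X|\lesssim C_\epsilon M^{-k}$. This is false for large $M$, because $(k+3)/2<k$.
\end{proof}

\section{Rougher boundaries}\label{rough_section}

Theorem~\ref{main_thm} leaves the following question open.

\begin{problem}\label{problem}
Let $A$ and $B$ be as in Theorem~\ref{MU_thm}. Must they be $\Gamma$-equidecomposable using Borel pieces for some $\Gamma$ of rank $k+2$? Is there at least a bound on the rank that depends only on $k$?
\end{problem}

We finish by showing that a positive answer to either part, even for $k=1$ and arbitrary pieces, has an arithmetic consequence. For $r=1$, the conclusion below is the analogue in cyclic groups of the polynomial-length arithmetic Kakeya conjecture (see \cite{GR} and \cite[Conjecture 4.1]{BCKKW}). It becomes weaker as $r$ grows, but we do not know a proof of it for any $r$.

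\begin{prop}\label{barrier_prop}
Suppose that any two subsets of $\R$ as in Theorem~\ref{MU_thm} are $\Gamma$-equidecomposable for some $\Gamma$ of rank at most $r$. Let $\eta,c>0$, let $M$ be sufficiently large, and let $N=\lceil M^\eta\rceil$. If $E\subset\Z/M\Z$ contains a translate of $\{\gamma\cdot u:\gamma\in\{0,\ldots,N-1\}^r\}$ for every $u\in(\Z/M\Z)^r$, then $|E|>M^{1-c}$.
\end{prop}

\begin{proof}
In this proof $R_N=\{0,\ldots,N-1\}^r$. Suppose that there are counterexamples $E$ for infinitely many $M$. Decreasing $\eta$, we may assume that $\eta<c$. Let $E'\subset\R/\Z=[0,1)$ be the union of the arcs $[a/M,(a+1)/M)$ with $a$ at distance at most $rN+1$ from $E$. For large $M$ we have $\lambda(E')\leq1/4$. Approximating each coordinate of $u\in(\R/\Z)^r$ by a multiple of $1/M$, we find an arc $X$ of length $1/M$ such that
\begin{equation}\label{contains}
X+\gamma\cdot u\subset E'\qquad\text{for all }\gamma\in R_N.
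\end{equation}
Let $E''=\bigcup_{0\leq a<M}[a/M,(a+\lambda(E'))/M)$. This set has the same measure as $E'$, and its density in every arc of length $1/M$ is $\lambda(E')$.

Choose such examples $(M_j,N_j,E_j',E_j'')$, with $M_j\geq8$ growing quickly, and integers $q_j\geq2$ such that $N_j^{1/2}\leq q_j\leq2N_j^{1/2}$ and $q_jM_j^2$ divides $q_{j+1}$. Put
\[A_j=(1+E_j')/q_j,\qquad B_j=(1+E_j'')/q_j,\qquad A=\bigcup_jA_j,\qquad B=\bigcup_jB_j.\]
Both $A_j$ and $B_j$ lie in $[1/q_j,2/q_j)$, and these intervals are disjoint. So $A$ and $B$ are Borel subsets of $[0,1)$ of the same positive measure.

To bound the dimension of their boundaries, let $s=2/\eta$, so that $M_j\leq q_j^s$. Given $\delta>0$, the sets with $q_j\geq1/\delta$ lie in $[0,2\delta]$. For each of the $O(\log(1/\delta))$ other indices $j$, the boundaries of $A_j$ and $B_j$ are covered by
\[O(\min\{q_j^s,1/(q_j\delta)\})=O(\delta^{-s/(s+1)})\]
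intervals of length $\delta$. Hence $\Delta(\partial A),\Delta(\partial B)\leq s/(s+1)<1$.

By hypothesis, $A$ and $B$ are equidecomposable using integer combinations of some $v_1,\ldots,v_r\in\R$. Fix $j$, let $u=q_j(v_1,\ldots,v_r)$ modulo $1$, and define a function on $\R/\Z$ by
\[g(y)=\sum_{m\in\Z}(\chi_A-\chi_B)\left(\frac{y+m}{q_j}\right).\]
Each piece of the equidecomposition contributes to $g$ a term $g'(y)-g'(y-\gamma'\cdot u)$, where $0\leq g'\leq q_j$ and $\gamma'\in\Z^r$ does not depend on $j$. It follows that, uniformly in $y$,
\begin{equation}\label{cancel}
N_j^{-r}\sum_{\gamma\in R_{N_j}}g(y+\gamma\cdot u)=O(q_j/N_j)=O(N_j^{-1/2}).
\end{equation}

On the other hand, for $i<j$ the sets $A_i$ and $B_i$ are unions of the same number of intervals of the form $[a/q_j,(a+1)/q_j)$, so their contributions to $g$ cancel. Thus $g=\chi_{E_j'}-\chi_{E_j''}+g''$, where $g''$ comes from the indices $i>j$ and $\int|g''|\leq2q_j/q_{j+1}\leq2/M_j^2$. Average the left side of \eqref{cancel} over the arc $X$ given by \eqref{contains}. The result is at least $1-1/4-2/M_j\geq1/2$. This contradicts \eqref{cancel} when $j$ is large.
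\end{proof}

\end{document}
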